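\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\coreg}{coreg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{variant}[theorem]{Variant}
\numberwithin{equation}{section}

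\begin{document}

\title[Derived invariance of canonical measures]{Derived invariance of canonical measures and log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Orlov's isomorphism between the pluricanonical and pluri-anticanonical forms of derived equivalent smooth complex projective varieties preserves integrals and log canonical thresholds. It follows that every birational map compatible with a derived equivalence is a $K$-equivalence, that the coregularity is a derived invariant, and that rational connectedness is a derived invariant in coregularity at most one.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi\colon D(X)\to D(Y)$ be an exact $\CC$-linear equivalence between the bounded derived categories of two smooth complex projective varieties, of dimension $n$. We study how closely $\Phi$ ties together their canonical divisors. Kawamata conjectured that birational varieties are derived equivalent exactly when they are $K$-equivalent, and he proved that $X$ and $Y$ are $K$-equivalent if $K_X$ or $-K_X$ is big \cite{Ka}. Without bigness $X$ and $Y$ need not be birational, and Uehara showed that they can be birational without being $K$-equivalent \cite{Ue}. What always exists is Orlov's isomorphism of graded rings \cite{Or}
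\[
\rho\colon\bigoplus_{m\in\ZZ}H^0(X,\omega_X^{m})\xrightarrow{\ \sim\ }\bigoplus_{m\in\ZZ}H^0(Y,\omega_Y^{m}).
\]

A $K$-equivalence gives more than an isomorphism of rings. By the change of variables formula, it preserves the integrals of forms and the singularities of their divisors. The problem is to decide whether an arbitrary derived equivalence has these properties, and which birational maps it forces to be $K$-equivalences. We prove that the properties always hold, and that the birational maps compatible with $\Phi$ are $K$-equivalences. No hypothesis is made on the dimension, the canonical class or the kernel.

To state the results, let $Z\subset X\times Y$ be the support of the kernel of $\Phi$, and fix smooth volume forms $dV_X$ and $dV_Y$. A nonzero section $s$ of $\omega_X^m$, with $m\ne0$, defines a measure $|s|^{2/m}$ on $X$. We write $\mu\asymp\mu'$ if $C^{-1}\mu\le\mu'\le C\mu$ for some constant $C$. The isomorphism $\rho$ may be multiplied by $c^m$ in degree $m$, for $c\in\CC^*$, and we call this a rescaling.

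\begin{theoremalpha}\label{A}
There are dense open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$, and smooth projective morphisms $f\colon X^\circ\to U$ and $g\colon Y^\circ\to U$ onto a smooth affine variety, with the following properties.
\begin{itemize}
\item[(a)] The fibers of $f$ and $g$ are connected and have torsion canonical bundle. Moreover
\[
Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ)\subset X^\circ\times_UY^\circ .
\]
\item[(b)] We have $f_*dV_X\asymp g_*dV_Y$.
\item[(c)] After a rescaling of $\rho$, for all $m\neq0$ and all nonzero $s\in H^0(X,\omega_X^m)$,
\[
f_*|s|^{2/m}\;=\;g_*|\rho(s)|^{2/m}.
\]
\end{itemize}
\end{theoremalpha}

The content of (b) is that a single constant works on the whole of the affine variety $U$. The estimate therefore carries information about the boundaries $X\setminus X^\circ$ and $Y\setminus Y^\circ$. When $f$ and $g$ are isomorphisms, it says precisely that $g^{-1}\circ f$ is a $K$-equivalence. In general it implies that $\rho$ preserves singularities.

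\begin{theoremalpha}\label{B}
\begin{itemize}
\item[(a)] For every $m\in\ZZ$ and every nonzero $s\in H^0(X,\omega_X^m)$,
\[
\lct(X,\dv s)=\lct(Y,\dv\rho(s)).
\]
The dual complexes of the divisors computing the two thresholds have the same dimension.
\item[(b)] Let $V_j\subset H^0(X,\omega_X^{m_j})$ be finitely many nonzero subspaces. Let $\mathfrak a_j$ and $\mathfrak b_j$ be the base ideals of $V_j$ and $\rho(V_j)$, and let $c_j\ge0$. Then $\rho$ identifies
\[
H^0\bigl(X,\omega_X^m\otimes\J(\textstyle\prod_j\mathfrak a_j^{c_j})\bigr)
\quad\text{with}\quad
H^0\bigl(Y,\omega_Y^m\otimes\J(\textstyle\prod_j\mathfrak b_j^{c_j})\bigr)
\]
for all $m\in\ZZ$, where $\J$ denotes the multiplier ideal.
\item[(c)] For $\epsilon=\pm1$ there is a bijection between the semipositively curved singular Hermitian metrics on $\omega_X^\epsilon$ and those on $\omega_Y^\epsilon$. It preserves the boundedness and the integrability exponents of the weights.
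\end{itemize}
\end{theoremalpha}

The closest earlier results identify the bases of particular fibrations, or compare the categories of their fibers. Toda \cite{To} relates the derived categories of $\dv s$ and $\dv\rho(s)$. Caucci, Lombardi and Pareschi \cite{CLP} use the support of the kernel to identify the Stein factorizations of the Albanese--Iitaka morphisms. Lieblich and Olsson \cite{LO} and Caucci and Lombardi \cite{CL} obtain equivalences between the general fibers of canonical and irregular fibrations. As far as we know, thresholds and integrals had been compared only when $\pm K_X$ is big, or in cases where the partners are classified. The exception is the $L^2$ norm on $H^0(X,\omega_X)$, which is part of the Mukai pairing.

We give three applications.

\medskip
\noindent{\bf Pseudonorms.} By Theorem \ref{A}(c), the rescaled $\rho$ is an isometry for all the pseudonorms $s\mapsto\int_X|s|^{2/m}$ studied by Chi and Yau \cite{CY}. See Corollary \ref{cor:norms}.

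\medskip
\noindent{\bf $K$-equivalence.} Consider the equivalence relation on $X\sqcup Y$ generated by $x\sim y$ for $(x,y)\in Z$. We call a birational map $\varphi\colon X\dashrightarrow Y$ \emph{compatible with $\Phi$} if $x\sim\varphi(x)$ for general $x$.

\begin{theoremalpha}\label{C}
Every birational map compatible with $\Phi$ is a $K$-equivalence.
\end{theoremalpha}

The argument of \cite{Ka} treats a birational map whose graph is a component of $Z$. In Theorem \ref{C} the graph need not even be contained in $Z$.

\medskip
\noindent{\bf Calabi--Yau pairs and rational connectedness.} A \emph{Calabi--Yau boundary} on $X$ is an effective $\QQ$-divisor $\Delta$ with $K_X+\Delta\sim_\QQ0$ and $(X,\Delta)$ log canonical. Its \emph{index} is the least $m>0$ such that $m\Delta\in|-mK_X|$. Its \emph{coregularity} is $n-1-\delta$, where $\delta$ is the dimension of the dual complex of $(X,\Delta)$, and $\delta=-1$ if the pair is klt. The minimum of these numbers over all $\Delta$ is denoted by $\coreg X$. It is $\infty$ if there is no such boundary (see \cite{Mo}).

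\begin{theoremalpha}\label{D}
\begin{itemize}
\item[(a)] There is a bijection between the Calabi--Yau boundaries on $X$ and on $Y$ which preserves the index, the coregularity and the klt property. In particular $\coreg X=\coreg Y$.
\item[(b)] The base of the maximal rationally connected fibration of $Y$ has dimension at most $\coreg X$.
\item[(c)] If $\coreg X\le1$, then $X$ is rationally connected if and only if $Y$ is.
\end{itemize}
\end{theoremalpha}

Part (c) holds in every dimension, but it is only a partial answer to the question whether rational connectedness is a derived invariant. We do not settle that question in general (see \S\ref{questions}).

\medskip
The proof of Theorem \ref{A} has three steps. The first, in \S\ref{fibrations}, refines Kawamata's comparison of $K_X$ and $K_Y$ on $Z$ to a pointwise estimate between the norms of $s$ and $\rho(s)$. The fibrations are Campana's quotients by the relation $\sim$, and the estimate propagates along their fibers. In the second step, in \S\ref{measures}, we lift $\Phi$ to the family of canonical covers of the fibers and use the Mukai pairing to compare their volumes. This gives (b) and (c) up to a factor $|h|^2$, with $h$ holomorphic on $U$. Finally, since $X$ has finite volume, $h\circ g$ is square integrable on $Y$, and so it is constant. Theorem \ref{B} is proved in \S\ref{singularities}, and Theorems \ref{C} and \ref{D} in \S\ref{applications}.

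\section{Background material}

All varieties are defined over $\CC$. For a variety $V$, we denote by $\cD(V)$ the $\CC$-linear stable $\infty$-category of quasi-coherent complexes.

\subsection{Kernels}\label{kernels}
Let $p$ and $q$ be the projections of $X\times Y$. By Orlov's theorem, $\Phi$ is the Fourier--Mukai functor with kernel some $\E\in D(X\times Y)$. Let $Z$ be the support of $\E$, with its reduced structure. We use the following facts from \cite[Chapters 5 and 6]{Hu}.

Both $\E^\vee\otimes p^*\omega_X[n]$ and $\E^\vee\otimes q^*\omega_Y[n]$ are kernels of $\Phi^{-1}$, so they are isomorphic. Hence the kernel of $\Phi^{-1}$ has support $Z$, and there is an isomorphism
\begin{equation}\label{theta}
\theta\colon\E\xrightarrow{\ \sim\ }\E\otimes N,\qquad N:=p^*\omega_X^{-1}\otimes q^*\omega_Y .
\end{equation}
It is unique up to a scalar, because $\Hom(\E,\E)=\CC$. We write $\theta^m\colon\E\to\E\otimes N^m$ for its iterates, with $m\in\ZZ$. The projections $Z\to X$ and $Z\to Y$ are surjective and have connected fibers.

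\subsection{Orlov's isomorphism on open subsets}
We say that nonempty open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$ are \emph{matched} if
\[
Z\cap(X^\circ\times Y)=Z\cap(X\times Y^\circ).
\]
We denote this intersection by $Z^\circ$, and the restriction of $\E$ to $X^\circ\times Y^\circ$ by $\E^\circ$.

\begin{lemma}\label{lem:rho}
If $X^\circ$ and $Y^\circ$ are matched, then $\E^\circ$ defines an equivalence $\Phi^\circ\colon\cD(X^\circ)\to\cD(Y^\circ)$. There is a unique isomorphism of graded rings
\[
\rho\colon\bigoplus_{m\in\ZZ}H^0(X^\circ,\omega_X^m)\longrightarrow\bigoplus_{m\in\ZZ}H^0(Y^\circ,\omega_Y^m)
\]
such that, for $s$ of degree $m$,
\begin{equation}\label{rho}
p^*s\cdot\theta^m=q^*\rho(s)\cdot\id\qquad\text{in }\ \Hom(\E^\circ,\E^\circ\otimes q^*\omega_Y^m).
\end{equation}
\end{lemma}

\begin{proof}
The convolution of $\E$ with the inverse kernel is the direct image of a complex on $X\times Y\times X$. Over $X^\circ\times X^\circ$ this complex is supported in $X^\circ\times Y^\circ\times X^\circ$. The same holds with $X$ and $Y$ exchanged. Therefore the restrictions of the two kernels are inverse to each other.

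It follows that convolution with $\E^\circ$ is an equivalence from $\cD(Y^\circ\times Y^\circ)$ to $\cD(X^\circ\times Y^\circ)$. It sends a line bundle $L$ on the diagonal to $\E^\circ\otimes q^*L$. Thus $t\mapsto q^*t\cdot\id$ is a bijection
\[
H^0(Y^\circ,L)\longrightarrow\Hom(\E^\circ,\E^\circ\otimes q^*L).
\]
The analogous statement holds on $X^\circ$. Since $\theta^m$ is invertible, \eqref{rho} defines a linear bijection in each degree. It is multiplicative because $\theta^{m}\theta^{m'}=\theta^{m+m'}$.
\end{proof}

By uniqueness, $\rho$ commutes with restriction to smaller matched subsets. For $X^\circ=X$ it is the isomorphism of the Introduction. Replacing $\theta$ by $c\theta$ rescales $\rho$.

\subsection{Quotients by chains}
We need the following theorem of Campana \cite{Ca}, in the form given in \cite[Theorem IV.4.16]{Ko}.

\begin{theorem}\label{thm:quotient}
Let $X$ be a normal projective variety and $T$ a projective variety. Let $Z\subset X\times T$ be a closed subset whose fibers $Z_t\subset X$ are connected and cover $X$. Call two points of $X$ equivalent if they are joined by a connected chain of sets $Z_t$. Then there are a dense open subset $X^\circ\subset X$ and a proper surjective morphism $f\colon X^\circ\to U$ whose fibers are equivalence classes. There is an integer $k$ such that any two points of a fiber are joined by a chain of length at most $k$.
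\end{theorem}

\subsection{Measures and thresholds}\label{thresholds}
If $s=a\,(dz_1\wedge\dots\wedge dz_n)^m$ in local coordinates, then $|s|^{2/m}$ is $|a|^{2/m}$ times the Lebesgue measure. The volume form $dV_X$ defines a smooth Hermitian metric on $\omega_X$ and on its powers, for which
\begin{equation}\label{metric}
|s|^{2/m}=\|s\|^{2/m}\,dV_X .
\end{equation}

Let $s$ be a nonzero section with $\dv s\ne0$, and let $\mu\colon T\to X$ be a log resolution of its divisor. Write $\mu^*\dv s=\sum N_iE_i$ and $K_{T/X}=\sum k_iE_i$. Then
\[
c:=\lct(X,\dv s)=\min_{N_i>0}\frac{k_i+1}{N_i}.
\]
Let $\nu(s)$ be the largest number of divisors $E_i$ which attain this minimum and have a common point. The dual complex of the divisors computing the threshold has dimension $\nu(s)-1$. In coordinates adapted to the $E_i$, the pullback of $\|s\|^{-2\lambda}dV_X$ is comparable to $\prod|z_i|^{2(k_i-\lambda N_i)}$ times the Lebesgue measure. Integrating over finitely many polydiscs which cover $T$, we get
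\begin{equation}\label{zeta}
\int_X\|s\|^{-2\lambda}dV_X\asymp(c-\lambda)^{-\nu(s)}\qquad\text{for }0\le\lambda<c,
\end{equation}
with a constant independent of $\lambda$. For $\lambda\ge c$ the integral diverges.

\subsection{Equivalences over a base}
Let $V$ be a smooth quasi-projective variety. By \cite[Theorem 8.9]{Toe}, the complex $\End(\id_{\cD(V)})$ computes the self-extensions of the structure sheaf of the diagonal. It therefore has no cohomology in negative degrees, and its $H^0$ is $\OO(V)$. Results similar to the next lemma are proved in \cite{To} and \cite{LO}.

\begin{lemma}\label{lem:linear}
Let $V\to S$ and $V'\to S$ be smooth projective morphisms to a smooth affine variety $S=\Spec A$. Let $\Psi\colon\cD(V)\to\cD(V')$ be a $\CC$-linear equivalence, and assume that the induced isomorphism $\OO(V)\to\OO(V')$ is a map of $A$-algebras. Then there is a perfect complex $\G$ on $V\times_SV'$ whose restriction to each fiber is the kernel of an equivalence $D(V_w)\to D(V'_w)$.
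\end{lemma}

\begin{proof}
An $A$-linear structure on $\cD(V')$ is the same as a morphism of $\mathbb E_2$-algebras $A\to\End(\id_{\cD(V')})$ over $\CC$ (see \cite[\S4.8.5]{Lu}). As $A$ is connective, such a morphism factors uniquely through the connective cover of the target, which is the ordinary ring $\OO(V')$. So an $A$-linear structure is determined by a ring homomorphism $A\to\OO(V')$. The hypothesis then says that $\Psi$ lifts to an $A$-linear equivalence.

An $A$-linear equivalence is given by a kernel $\G$ on $V\times_SV'$. Since $V$ and $V'$ are smooth and proper over $A$ and $\Psi$ preserves compact objects, $\G$ is perfect \cite[Theorems 8.9 and 8.15]{Toe}. The same applies to $\Psi^{-1}$, and the two kernels remain inverse to each other after base change to a point of $S$.
\end{proof}

\section{The fibrations attached to an equivalence}\label{fibrations}

\subsection{A pointwise estimate}
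Part (a) of the next proposition is due to Kawamata \cite{Ka}. The same construction gives part (b).

\begin{proposition}\label{prop:estimate}
\begin{itemize}
\item[(a)] For every curve $\Gamma\subset Z$ we have $p^*K_X\cdot\Gamma=q^*K_Y\cdot\Gamma$.
\item[(b)] There is a constant $C\ge1$ such that, for all matched subsets, all $s\in H^0(X^\circ,\omega_X^m)$ and all $(x,y)\in Z^\circ$,
\[
C^{-|m|}\,\|s(x)\|\le\|\rho(s)(y)\|\le C^{|m|}\,\|s(x)\| .
\]
If $m=0$, then $\rho(s)(y)=s(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\cH$ be the direct sum of the cohomology sheaves of $\E$. The isomorphism $\cH\cong\cH\otimes N$ induced by $\theta$ makes $\cH$ a module over the commutative algebra $\bigoplus_{m\in\ZZ}N^{-m}$. The image of this algebra in $\mathcal End(\cH)$ is a coherent sheaf of algebras with support $Z$. Let $\Sigma$ be its relative spectrum. Then $\Sigma$ is finite over $X\times Y$, with image $Z$, and it is a closed subscheme of the complement of the zero section in $N$. Its points are triples $(x,y,t)$, where $t\colon\omega_X|_x\to\omega_Y|_y$ is a linear isomorphism.

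The pullback of $N$ to $\Sigma$ is trivial, and every curve in $Z$ is dominated by a curve in $\Sigma$. This proves (a).

Choose local frames of $\omega_X$ and $\omega_Y$. Then $\theta$ acts on $\cH$ as multiplication by the fiber coordinate $t$ of $N$. By \eqref{rho}, the function $p^*s\cdot t^m-q^*\rho(s)$ annihilates $\cH$ over $X^\circ\times Y^\circ$. Hence
\[
t^{m}\bigl(s(x)\bigr)=\rho(s)(y)
\]
for every point $(x,y,t)$ of $\Sigma$ over $Z^\circ$. Since $\Sigma$ is compact, the norms of $t$ and $t^{-1}$ are bounded on it. This proves (b).
\end{proof}

\subsection{Construction of the fibrations}
As in \cite[\S3]{CLP}, the two bases are identified by means of $Z$. Here the fibrations themselves are also constructed from $Z$.

\begin{proposition}\label{prop:fibrations}
There are matched subsets $X^\circ$ and $Y^\circ$, a smooth affine variety $U=\Spec R$, and surjective smooth projective morphisms $f\colon X^\circ\to U$ and $g\colon Y^\circ\to U$, with connected fibers $F_u$ and $G_u$, such that the following hold.
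\begin{itemize}
\item[(a)] The sets $F_u\sqcup G_u$ are equivalence classes for $\sim$. In particular $Z^\circ\subset X^\circ\times_UY^\circ$.
\item[(b)] The canonical bundles of all the $F_u$ and $G_u$ have the same finite order $r$. There is a nowhere vanishing $\sigma\in H^0(X^\circ,\omega_X^r)$ such that, with $\sigma'=\rho(\sigma)$,
\[
\bigoplus_mH^0(X^\circ,\omega_X^m)=R[\sigma^{\pm1}],\qquad
\bigoplus_mH^0(Y^\circ,\omega_Y^m)=R[\sigma'^{\pm1}].
\]
The map $\rho$ is $R$-linear.
\item[(c)] There is a constant $C_1$ such that, for all $s\in H^0(X^\circ,\omega_X^m)$, all $u\in U$, and all $x\in F_u$ and $y\in G_u$,
\[
C_1^{-|m|}\,\|s(x)\|\le\|\rho(s)(y)\|\le C_1^{|m|}\,\|s(x)\| .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:quotient} to $Z\subset X\times Y$. After shrinking $U$, we may assume that $U=\Spec R$ is smooth and affine and that $f$ is smooth. Its fibers are connected, so $\OO(X^\circ)=R$.

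For $A\subset X$ write $Z(A)=q(Z\cap p^{-1}A)$, and define $Z(B)\subset X$ similarly for $B\subset Y$. These operations preserve closed subsets. They also preserve connected closed subsets, because the projections of $Z$ are proper with connected fibers. Put $Y^\circ=Z(X^\circ)$. As $X^\circ$ is a union of equivalence classes, the complement of $Y^\circ$ is $Z(X\setminus X^\circ)$. So $Y^\circ$ is open, and it is matched with $X^\circ$.

Let $g\colon Y^\circ\to U$ be the morphism defined by $\rho\colon R\to\OO(Y^\circ)$. The last assertion of Proposition \ref{prop:estimate} gives $g\circ q=f\circ p$ on $Z^\circ$. Since $Z^\circ$ is proper over $U$ and surjects onto $Y^\circ$, the morphism $g$ is proper, hence projective. Its fibers are the connected sets $G_u=Z(F_u)$. This proves (a). We shrink $U$ so that $g$ is smooth.

Say that a closed subset of $X$, or of $Y$, is \emph{null} if the canonical class of the ambient variety has degree zero on every curve contained in it. If $A\subset X$ is null, then so is $Z(A)$. Indeed, a curve in $Z(A)$ is dominated by a curve $\Gamma\subset Z\cap p^{-1}A$, and $q^*K_Y\cdot\Gamma=p^*K_X\cdot\Gamma=0$. The same holds for subsets of $Y$. Now $F_u$ is obtained from any one of its points by applying $Z(-)$ a total of $2k$ times. Hence $F_u$ is null, and $\omega_{F_u}\cong\omega_X|_{F_u}$ is numerically trivial. By the Beauville--Bogomolov decomposition \cite{Be}, it is torsion.

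For $m>0$, let $U_m\subset U$ be the set of points at which $\omega_{F_u}^m$ is trivial. It is closed, being the locus where this numerically trivial bundle has a nonzero section. The countably many sets $U_m$ cover $U$, so one of them equals $U$. Let $r$ be the least index for which this happens, and shrink $U$ so that $U_m$ is empty for $m<r$. By Grauert's theorem, $f_*\omega_X^r$ is a line bundle whose pullback is $\omega_X^r|_{X^\circ}$. After shrinking again, it is generated by a section $\sigma$. This gives the first ring in (b), and $\rho$ gives the second.

In particular $\sigma'$ vanishes nowhere, and $g_*\omega_Y^m=0$ for $0<m<r$. By generic base change, after a last shrinking, every $\omega_{G_u}$ has order exactly $r$.

Finally, any $x\in F_u$ is joined to any $y\in G_u$ by at most $2k+1$ pairs in $Z^\circ$. So (c) follows from Proposition \ref{prop:estimate}, with $C_1=C^{2k+1}$.
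\end{proof}

This proves Theorem \ref{A}(a). We keep this notation for the rest of the paper. We set $d=n-\dim U$, and we shrink $U$ so that $\omega_U$ has a nowhere vanishing section $\eta$.

\section{Derived invariance of the canonical measures}\label{measures}

\subsection{The family of canonical covers}
Bridgeland and Maciocia \cite{BM} lift equivalences to canonical covers. We need such a lift for all the fibers at once, and we obtain it by passing to
\[
X^\sharp=\Spec_{X^\circ}\bigoplus_{m\in\ZZ}\omega_X^m,\qquad
Y^\sharp=\Spec_{Y^\circ}\bigoplus_{m\in\ZZ}\omega_Y^m .
\]
A point of $X^\sharp$ is a pair $(x,\xi)$ with $\xi\in\omega_X|_x$ nonzero. A section $s$ of $\omega_X^m$ defines the function $s(x)/\xi^m$. Let $S=U\times\CC^*$, and consider the morphism
\[
f^\sharp\colon X^\sharp\to S,\qquad(x,\xi)\mapsto\bigl(f(x),\,\sigma(x)/\xi^r\bigr).
\]
It factors through an \'etale cover of degree $r$ of $X^\circ\times\CC^*$, so it is smooth and projective. Its fiber $\widetilde F_w$ over $w=(u,z)$ is the canonical cover of $F_u$. This is connected, because $\omega_{F_u}$ has order exactly $r$. Using $\sigma'$, we define $g^\sharp\colon Y^\sharp\to S$ and its fibers $\widetilde G_w$ in the same way.

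\begin{lemma}\label{lem:lift}
There is a perfect complex $\G$ on $X^\sharp\times_SY^\sharp$ which induces an equivalence $D(\widetilde F_w)\to D(\widetilde G_w)$ for every $w\in S$.
\end{lemma}

\begin{proof}
The algebra $\bigoplus_{m\ge0}\omega_X^m$ is the free associative algebra on $\omega_X$. Its modules in $\cD(X^\circ)$ are thus the pairs $(K,\phi)$ with $\phi\colon K\otimes\omega_X\to K$. The category $\cD(X^\sharp)$ is the full subcategory of the pairs for which $\phi$ is invertible. The same description applies to $\cD(Y^\sharp)$.

Now $\theta$ gives an isomorphism of functors
\[
\Phi^\circ(-\otimes\omega_X)\cong\Phi^\circ(-)\otimes\omega_Y .
\]
Therefore $\Phi^\circ$ induces a $\CC$-linear equivalence $\Psi\colon\cD(X^\sharp)\to\cD(Y^\sharp)$.

The function defined by $s\in H^0(X^\circ,\omega_X^m)$ acts on the object $K$ underlying a pair $(K,\phi)$ as the composition
\[
K\xrightarrow{\ s\ }K\otimes\omega_X^m\xrightarrow{\ \phi^m\ }K .
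\]
By \eqref{rho}, the functor $\Phi^\circ$ takes this endomorphism to the action of $\rho(s)$ on the object underlying $\Psi(K,\phi)$. A function on $Y^\sharp$ is determined by its action on the object underlying $\OO_{Y^\sharp}$. So the isomorphism $\OO(X^\sharp)\to\OO(Y^\sharp)$ induced by $\Psi$ is $\rho$. This is a map of $\OO(S)$-algebras by construction, and Lemma \ref{lem:linear} applies.
\end{proof}

\subsection{Comparison along the fibers}

\begin{proposition}\label{prop:h}
There is a nowhere vanishing holomorphic function $h$ on $U$ such that
\[
f_*|\sigma|^{2/r}=|h|^2\,g_*|\sigma'|^{2/r}.
\]
\end{proposition}

\begin{proof}
The Mukai vectors of the kernels $\G_w$ are the restrictions of a single rational cohomology class on $X^\sharp\times_SY^\sharp$. Its component of degree $2d$ defines a morphism of local systems
\[
\gamma\colon R^df^\sharp_*\QQ\longrightarrow R^dg^\sharp_*\QQ .
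\]
The cohomological transform of an equivalence preserves the Mukai pairing and the sums $\bigoplus_{i-j=l}H^{i,j}$ \cite[Propositions 5.39 and 5.44]{Hu}. For $l=d$ this sum is just $H^{d,0}$. Hence on $H^{d,0}(\widetilde F_w)$ the transform agrees with $\gamma_w$, and it maps this space isomorphically onto $H^{d,0}(\widetilde G_w)$. The transform commutes with complex conjugation. The Mukai pairing of a holomorphic $d$-form $a$ with $\bar a$ is $\int|a|^2$ times a nonzero constant which depends only on $d$. Therefore
\begin{equation}\label{isometry}
\int_{\widetilde G_w}|\gamma_w(a)|^2=\int_{\widetilde F_w}|a|^2\qquad\text{for all }a\in H^{d,0}(\widetilde F_w).
\end{equation}

The map $\widetilde F_w\to F_u$ is \'etale. So the formula $\alpha(x,\xi)=\xi/f^*\eta$ defines a nowhere vanishing relative $d$-form $\alpha$ on $X^\sharp$ over $S$. Define $\beta$ on $Y^\sharp$ in the same way. These forms are holomorphic frames of the bundles of $(d,0)$-classes. Hence
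\[
\gamma(\alpha)=h\,\beta
\]
for a nowhere vanishing holomorphic function $h$ on $S$.

We claim that $h$ depends only on $u$. Let $\lambda\in\CC^*$ act on $X^\sharp$ and $Y^\sharp$ by $\xi\mapsto\lambda\xi$, and on $S$ by $(u,z)\mapsto(u,\lambda^{-r}z)$. For fixed $w$, the homomorphism
\[
\lambda^*\circ\gamma_{\lambda w}\circ(\lambda^*)^{-1}\colon H^d(\widetilde F_w,\QQ)\longrightarrow H^d(\widetilde G_w,\QQ)
\]
is locally constant in $\lambda$, so it equals $\gamma_w$. Since $\lambda^*\alpha=\lambda\alpha$ and $\lambda^*\beta=\lambda\beta$, we get $h(\lambda w)=h(w)$. This proves the claim.

On the degree $r$ cover $\{\xi^r=\sigma(x)\}$ of $X^\circ$, the measure $|\sigma|^{2/r}$ pulls back to $|\xi|^2$. By Fubini's theorem,
\[
f_*|\sigma|^{2/r}=\frac1r\Bigl(\int_{\widetilde F_{(u,1)}}|\alpha|^2\Bigr)|\eta|^2,\qquad
g_*|\sigma'|^{2/r}=\frac1r\Bigl(\int_{\widetilde G_{(u,1)}}|\beta|^2\Bigr)|\eta|^2 .
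\]
The proposition now follows from \eqref{isometry}.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
The function $h$ is constant. We have $f_*dV_X\asymp g_*dV_Y$ and, after a rescaling of $\rho$,
\[
f_*|s|^{2/m}=g_*|\rho(s)|^{2/m}
\]
for all $m\ne0$ and all nonzero $s\in H^0(X^\circ,\omega_X^m)$.
\end{theorem}

\begin{proof}
Set $\psi(u)=\max_{F_u}\|\sigma\|^{2/r}$. This is a positive continuous function on $U$. By Proposition \ref{prop:fibrations}(c),
\begin{equation}\label{psi}
\|\sigma\|^{2/r}\asymp\psi\circ f\ \text{ on }X^\circ,\qquad
\|\sigma'\|^{2/r}\asymp\psi\circ g\ \text{ on }Y^\circ .
\end{equation}
In view of \eqref{metric}, this gives
\[
f_*|\sigma|^{2/r}\asymp\psi\,f_*dV_X,\qquad g_*|\sigma'|^{2/r}\asymp\psi\,g_*dV_Y .
\]
By Proposition \ref{prop:h} we obtain
\begin{equation}\label{withh}
f_*dV_X\asymp|h|^2\,g_*dV_Y .
\end{equation}

The left-hand side has finite mass, because $X$ is compact. Therefore
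\[
\int_{Y^\circ}|h\circ g|^2\,dV_Y<\infty .
\]
A square integrable holomorphic function on the complement of a proper analytic subset extends holomorphically across it. So $h\circ g$ extends to the compact manifold $Y$, and $h$ is a nonzero constant. Now \eqref{withh} gives $f_*dV_X\asymp g_*dV_Y$.

Replacing $\theta$ by $|h|\theta$ does not change $f$ or $g$, and it multiplies $|\sigma'|^{2/r}$ by $|h|^2$. After this rescaling,
\begin{equation}\label{equal}
f_*|\sigma|^{2/r}=g_*|\sigma'|^{2/r}.
\end{equation}
Finally, a nonzero section of degree $m$ has the form $s=a\sigma^{m/r}$ with $a\in R$, and then $\rho(s)=a\sigma'^{m/r}$. It remains to multiply \eqref{equal} by $|a|^{2/m}$.
\end{proof}

This completes the proof of Theorem \ref{A}. From now on $\rho$ is normalized by \eqref{equal}.

\begin{corollary}\label{cor:norms}
Let $s_j\in H^0(X,\omega_X^{m_j})$ be finitely many nonzero sections, and let $c_j$ be real numbers with $\sum c_jm_j=1$. Then
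\[
\int_X\prod_j|s_j|^{2c_j}=\int_Y\prod_j|\rho(s_j)|^{2c_j}\qquad\text{in }(0,\infty].
\]
In particular $\rho$ preserves the pseudonorms $\int|s|^{2/m}$.
\end{corollary}

\begin{proof}
Write $s_j=a_j\sigma^{m_j/r}$ with $a_j\in R$, and integrate $\prod|a_j|^{2c_j}$ against the two sides of \eqref{equal}. The complements of $X^\circ$ and $Y^\circ$ have measure zero.
\end{proof}

\section{Derived invariance of thresholds}\label{singularities}

\subsection{Comparison of integrals}

\begin{lemma}\label{lem:compare}
There is a constant $C_2$ with the following property. Let $a\colon X^\circ\to[0,\infty]$ and $b\colon Y^\circ\to[0,\infty]$ be Borel functions. Assume that, for some $M\ge1$,
\[
M^{-1}a(x)\le b(y)\le M\,a(x)\qquad\text{whenever }f(x)=g(y).
\]
Then
\[
(C_2M)^{-1}\int a\,dV_X\le\int b\,dV_Y\le C_2M\int a\,dV_X .
\]
\end{lemma}

\begin{proof}
Since $f$ and $g$ are proper submersions, $dV_X$ and $dV_Y$ induce probability measures on the fibers. Let $\bar a(u)$ and $\bar b(u)$ be the averages of $a$ on $F_u$ and of $b$ on $G_u$. Then $M^{-1}\bar a\le\bar b\le M\bar a$. The two integrals equal $\int\bar a\,f_*dV_X$ and $\int\bar b\,g_*dV_Y$, so the assertion follows from Theorem \ref{thm:main}.
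\end{proof}

\subsection{Divisors and multiplier ideals}

\begin{proof}[Proof of Theorem \ref{B}(a) and (b)]
By Proposition \ref{prop:estimate}, applied with $X^\circ=X$, the section $s$ has a zero if and only if $\rho(s)$ does. If neither has one, both thresholds are infinite and both dual complexes are empty. Otherwise, Proposition \ref{prop:fibrations}(c) and Lemma \ref{lem:compare} give
\[
\int_X\|s\|^{-2\lambda}dV_X\asymp\int_Y\|\rho(s)\|^{-2\lambda}dV_Y ,
\]
uniformly for $\lambda$ in any bounded interval. By \S\ref{thresholds}, the thresholds are equal and $\nu(s)=\nu(\rho(s))$. This is (a).

For (b), choose a basis $(s_{ji})_i$ of each $V_j$. By the analytic description of multiplier ideals \cite[\S9.3.D]{La}, a section $t$ of $\omega_X^m$ lies in $\omega_X^m\otimes\J(\prod\mathfrak a_j^{c_j})$ if and only if
\[
\int_X\|t\|^2\prod_j\Bigl(\sum_i\|s_{ji}\|^2\Bigr)^{-c_j}dV_X<\infty .
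\]
By Proposition \ref{prop:fibrations}(c) and Lemma \ref{lem:compare}, this is equivalent to the same condition for $\rho(t)$ and the $\rho(s_{ji})$.
\end{proof}

\subsection{Singular metrics}
For $\epsilon=\pm1$, the semipositively curved singular metrics on $\omega_X^\epsilon$ are those of the form $e^{-\phi}\|\cdot\|^2$, where $\phi\not\equiv-\infty$ and $\phi-\log\|e\|^2$ is plurisubharmonic for every local holomorphic frame $e$ of $\omega_X^\epsilon$. Let $P_\epsilon(X)$ be the set of these weights $\phi$. The following is the precise form of Theorem \ref{B}(c). It applies even when no nonzero power of $\omega_X$ has a section.

\begin{theorem}\label{thm:metrics}
There is a bijection $P_\epsilon(X)\to P_\epsilon(Y)$, written $\phi\mapsto\phi'$, with the following properties. The weight $\phi$ is bounded if and only if $\phi'$ is. For every $\lambda>0$, the function $e^{-\lambda\phi}$ is integrable if and only if $e^{-\lambda\phi'}$ is.
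\end{theorem}

\begin{proof}
Locally on $X^\circ$ there is a frame $e$ with $e^r=\sigma^\epsilon$. So the function $\phi-\frac{2\epsilon}r\log\|\sigma\|$ is plurisubharmonic on $X^\circ$. By the maximum principle it is constant, possibly $-\infty$, on each $F_u$. It therefore equals $\chi\circ f$ for a function $\chi$ on $U$, which is plurisubharmonic because $f$ has local holomorphic sections. On $Y^\circ$ define
\[
\phi'=\chi\circ g+\frac{2\epsilon}r\log\|\sigma'\| .
\]
By Proposition \ref{prop:fibrations}(c),
\begin{equation}\label{weights}
\phi(x)-2\log C_1\le\phi'(y)\le\phi(x)+2\log C_1\qquad\text{whenever }f(x)=g(y).
\end{equation}
As $\phi$ is bounded above, so is $\phi'$. A plurisubharmonic function which is locally bounded above near a proper analytic subset extends uniquely across it. Hence $\phi'$ extends to a unique element of $P_\epsilon(Y)$.

The symmetric construction gives the inverse map. The two stated properties follow from \eqref{weights} and Lemma \ref{lem:compare}.
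\end{proof}

\section{$K$-equivalence and rational connectedness}\label{applications}

\subsection{Compatible birational maps}

\begin{proof}[Proof of Theorem \ref{C}]
By Proposition \ref{prop:fibrations}(a), a birational map $\varphi$ is compatible with $\Phi$ if and only if $g\circ\varphi=f$. In that case $X^\circ$ and $Y^\circ$ are smooth, proper over $U$, and birational over $U$. So $\varphi^*\sigma'$ is a regular section of $\omega_X^r$ on $X^\circ$, say $\varphi^*\sigma'=a\sigma$ with $a\in R$. By the change of variables formula and \eqref{equal},
\[
|a|^{2/r}f_*|\sigma|^{2/r}=f_*|\varphi^*\sigma'|^{2/r}=g_*|\sigma'|^{2/r}=f_*|\sigma|^{2/r}.
\]
Hence $|a|=1$.

Let $\mu\colon T\to X$ and $\mu'\colon T\to Y$ be a smooth projective resolution of $\varphi$. On a dense open subset of $T$ we have $\mu^*|\sigma|^{2/r}=\mu'^*|\sigma'|^{2/r}$. By \eqref{metric} and \eqref{psi} it follows that
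\[
\mu^*dV_X\asymp\mu'^*dV_Y
\]
on this subset, and so on all of $T$ by continuity. Thus the ratio of the Jacobians of $\mu$ and $\mu'$ is locally bounded, and so is its inverse. The two Jacobians therefore have the same divisor, that is, $K_{T/X}=K_{T/Y}$.
\end{proof}

\subsection{Calabi--Yau pairs}
We use two known facts. First, the dimension of the dual complex of a log canonical pair can be computed either on a log resolution, from the divisors of log discrepancy zero, or on a dlt modification \cite[Proposition 11]{dFKX}. In particular, a pair of coregularity $c$ has a dlt modification with a stratum of dimension $c$. Second, if a projective dlt Calabi--Yau pair has a dominant rational map to a non-uniruled variety, then each of its log canonical centers dominates that variety \cite[Proposition 19]{KX}.

\begin{proof}[Proof of Theorem \ref{D}]
(a) An effective $\QQ$-divisor $\Delta$ with $K_X+\Delta\sim_\QQ0$ has the form $\frac1m\dv s$, with $m>0$ and $s\in H^0(X,\omega_X^{-m})$. Put
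\[
\Delta'=\tfrac1m\dv\rho(s).
\]
For given $m$, the section $s$ is unique up to a scalar. Since $\rho$ is multiplicative, $\Delta'$ does not depend on $m$. The map $\Delta\mapsto\Delta'$ is a bijection onto the corresponding set of divisors on $Y$, and it preserves the index.

The pair $(X,\Delta)$ is log canonical if and only if $\lct(X,\dv s)\ge1/m$, and it is klt if and only if the inequality is strict. In the klt case its coregularity is $n$. In the case of equality it is $n-\nu(s)$. So (a) follows from Theorem \ref{B}(a).

(b) Let $B$ be the base of the maximal rationally connected fibration of $Y$. It is not uniruled, by \cite{GHS}. We may assume that $c=\coreg X$ is less than $n$. By (a), there is a Calabi--Yau boundary of coregularity $c$ on $Y$. A dlt modification of this pair has a log canonical center of dimension $c$, and this center dominates $B$. Hence $\dim B\le c$.

(c) By (a) the hypothesis is symmetric in $X$ and $Y$, so we may assume that $X$ is rationally connected. Then $h^0(X,\Omega^1_X)=0$. The number of holomorphic $1$-forms is a derived invariant \cite{PS}, so $h^0(Y,\Omega_Y^1)=0$. By (b), the base $B$ is a point or a curve of positive genus. In the second case $Y$ would have a nonzero holomorphic $1$-form. So $B$ is a point, and $Y$ is rationally connected.
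\end{proof}

\section{Variants and questions}

\subsection{Morphisms compatible with the kernel}
Theorem \ref{A} also compares the singular fibers of any two morphisms which agree on $Z$.

\begin{variant}\label{var:base}
Let $a\colon X\to T$ and $b\colon Y\to T$ be morphisms to a projective variety such that $Z\subset X\times_TY$ as sets. Then $a_*dV_X\asymp b_*dV_Y$. If $D$ is an effective Cartier divisor on $T$ which does not contain $a(X)$, then
\[
\lct(X,a^*D)=\lct(Y,b^*D),
\]
and the dual complexes of the divisors computing these thresholds have the same dimension.
\end{variant}

\begin{proof}
The map $a\sqcup b$ is constant on the equivalence classes of $\sim$. Hence $a(x)=b(y)$ whenever $f(x)=g(y)$. Lemma \ref{lem:compare} therefore applies, with $M=1$, to the pullbacks of any nonnegative Borel function on $T$. This gives the first assertion. For the second, let $s_D$ be a section defining $D$, and choose a continuous metric on $\OO_T(D)$. Apply the first assertion to $\|s_D\|^{-2\lambda}$ and use \eqref{zeta}, which holds for sections of any line bundle.
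\end{proof}

For example, it is shown in \cite[\S3]{CLP} that the Albanese--Iitaka morphisms of $X$ and $Y$ satisfy the hypothesis, once their targets are suitably identified.

\subsection{Questions}\label{questions}
Suppose that $X$ is rationally connected and that $\coreg X=2$. Abuaf has proved that $h^{2,0}$ is a derived invariant \cite{Ab}. Together with Theorem \ref{D}(b), this shows that $Y$ is either rationally connected or has a rationally connected fibration over a non-uniruled surface with $p_g=q=0$. We do not know how to exclude the second possibility, because the integrals considered here involve only forms of top degree.

Theorem \ref{B} identifies only the dimensions of the dual complexes. It is natural to ask whether their rational homology is a derived invariant as well.

\end{document}
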